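\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\h}{\mathfrak H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\lmod}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\ent}{\mathsf e}
\newcommand{\D}{\mathcal D}
\newcommand{\dv}{\tfrac{dx\,dy}{y^2}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\begin{center}
{\sc\LARGE Rankin Triple Products\\[4pt] and the Weyl Bound}\\[12pt]
Claude. Autonomous unpublished manuscript\\[24pt]
{\Large\bf Abstract}
\end{center}

Let $\psi$ be an $L^2$-normalized Hecke--Maass cusp form on
$\SL_2\Z\lmod\h$ with eigenvalue $\frac14+t^2$. We show that its third
moment, with or without a smooth weight, is $O(t^{-1/3+\eps})$. As a power of
the eigenvalue the exponent is $-\frac16$, twice the exponent $-\frac1{12}$ of
Watson's thesis. We also prove the Weyl bound
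\[
L(\tfrac12,\psi_1\times\psi_2\times\psi_3)\ll T^{\frac43+\eps}
\]
for three such forms with even product, all of them varying, provided that the
$t_j$ and the four numbers $|t_1\pm t_2\pm t_3|$ have the same order of
magnitude $T$. The convexity bound is $T^{2+\eps}$. Both results are
unconditional.

Wang--Zhang recently showed that Watson's rate $t^{-1/6}$ is the best that
local $L^2$ information can give. We use $L^3$ information instead. On every
hyperbolic surface, if the $t_j$ are the sides of a non-degenerate triangle, we
prove that
\[
\int\psi_1\psi_2\psi_3\ll T^{-\frac13+\eps}\,
\|\psi_1\|_3\,\|\psi_2\|_3\,\|\psi_3\|_3 .
\]
Arithmetic enters only at the end, through Ki's $L^4$ bound and Watson's triple
product identity.

Behind this inequality is an $L^3$ estimate for an oscillatory bilinear Fourier
multiplier, whose proof has two parts. The first converts a supposed
counterexample into a random incidence between points and curves, by following
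large wave packets through all scales. Orthogonality and the triangle inequality
become inequalities between entropies. The second part shows that these are
incompatible with the Furstenberg set theorem of Ren--Wang, in the curvilinear
form due to Orponen--Py\"or\"al\"a--Yi. The applications, and a comparison with
earlier bounds, are in the last chapter.

The Lindel\"of Hypothesis predicts $t^{-1+\eps}$ for the unweighted third
moment. We do not reach this, and the exponent $\frac13$ in our multiplier
estimate cannot be raised.

\tableofcontents

\chapter{Flags}

\section{Basic Setup}\label{setup}

In the first three chapters, $\lambda\to\infty$ along a sequence, which we thin
out whenever convenient. Set $\rho=\lambda^{-1/3}$. The symbol $\log$ and all
Shannon entropies $H$ refer to the base $1/\rho$.

Let $S(u,v)$ be a real function, possibly depending on $\lambda$, which stays in
a bounded subset of $C_c^\infty(\R^2)$. Put $\Xi=S_v-S_u$, and call $S$
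\emph{non-degenerate} on a set if $|\Xi_{uv}|\gg1$ there. Let $J$ be a square of
fixed size, and assume that $S$ is non-degenerate on the concentric square $20J$.

A \emph{flag} is a quadruple $(u,v,p,q)$ with $(u,v)\in2J$, $p\ll1$ and
$p-q=\Xi(u,v)$. Thus the point $(v,q)$ lies on a curve indexed by $(u,p)$. Write
$[a]_x$ for the largest element of $\rho^x\Z$ not exceeding $a$. For
$0\le x,y\le\frac32$ and $0\le z\le x+y$, define
\begin{gather*}
U_x=[u]_x,\qquad V_y=[v]_y,\\
P_{x,y,z}=\big(U_x,\,V_y,\,[\,p-\Xi(u,V_y)]_z\big),\qquad P_{x,y}=P_{x,y,x+y}.
\end{gather*}
For straight lines, such boxes were used by Cohen--Pohoata--Zakharov \cite{cpz}.

We say that one variable \emph{determines} another if it leaves at most
$\lambda^{o(1)}$ possibilities for it, and that two variables are
\emph{equivalent} if each determines the other. The estimate
\begin{equation}\label{dd}
\Xi(u,v)-\Xi(u',v)-\Xi(u,v')+\Xi(u',v')\ll|u-u'|\,|v-v'|
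\end{equation}
gives three facts, each with only $O(1)$ possibilities. First, $P_{x,y,z}$
determines every $P$ with smaller indices. Second, for $x'\ge x$ and $y'\ge y$,
the triple $(P_{x,y,z},U_{x'},V_{y'})$ is equivalent to $P_{x',y',z}$. Third,
replacing the last entry of $P_{x,y,z}$ by $[\,q+\Xi(U_x,v)]_z$ gives an
equivalent variable. So every statement has a \emph{mirror image}, obtained by
exchanging $(u,p,x)$ with $(v,q,y)$ and changing the sign of $\Xi$.

Now consider a sequence of random flags, each taking finitely many values. Call
it \emph{uniform} if there is a function $\ent(x,y,z)$ such that $P_{x,y,z}$ takes
at most $\rho^{-\ent-o(1)}$ values (atoms), each with probability at most
$\rho^{\ent-o(1)}$.

Any sequence can be made uniform by conditioning. For each $(x,y,z)$ in a grid of
mesh $1/n$, record to within a factor 2 the probability of the atom containing
the flag. Ignoring atoms of probability below $\lambda^{-10}$, there are
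$(\ln\lambda)^{O(n^3)}$ possible records, and we condition on the likeliest.
Then let $n\to\infty$ slowly and pass to a subsequence. Raising one index by
$\eta$ splits an atom into $O(\rho^{-\eta})$ parts, so $\ent$ exists everywhere,
is Lipschitz, and the $o(1)$ is uniform.

For a uniform sequence, $H(P_{x,y,z})\to\ent(x,y,z)$. We keep the letter $H$ for
limiting entropies, and write
\begin{gather*}
\ent(x,y)=\ent(x,y,x+y),\qquad E(x,y)=x+y-\ent(x,y),\\
F_y(a,b)=H(U_b\mid P_{a,\,y+b-a}),\qquad F^\circ_y(a,b)=F_y(a,b)-\tfrac12(b-a),
\end{gather*}
where $a\le b$. The slopes of $\ent(\cdot,y)$ lie in $[0,2]$. The quantity
$F_y(a,b)$ counts the curves through a typical point. By the facts above and the
chain rule, it is non-increasing in $y$, and
\begin{equation}\label{subadd}
F_y(a,b)\le F_y(a,c)+F_y(c,b)\qquad\text{for }a\le c\le b.
\end{equation}

\section{Projections}

A family in $C^2[-2,2]$ is \emph{transversal} with constant $\mathfrak T$ if any
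two members satisfy $|f-g|+|f'-g'|\ge\mathfrak T^{-1}\|f-g\|_{C^2}$ at every
point. Write $|\cdot|_\delta$ for covering numbers. A set $Y$ is a
$(\delta,s,C)$-\emph{set} if $|Y\cap B|_\delta\le Cr^s|Y|_\delta$ for all balls
$B$ of radius $r\in[\delta,1]$. We quote the following extension of the theorem
of Ren--Wang \cite{rw}, from \cite[Theorem 1.11]{opy}.

\begin{quote}\it
Given $s\in(0,1]$, $t\in[0,2]$ and $\mathfrak T,\eta>0$, there is $\eps>0$ such
that the following holds for small dyadic $\delta$. Let $\mathcal F$ be a
non-empty $(\delta,t,\delta^{-\eps})$-set in the unit ball of $C^2[-2,2]$,
transversal with constant $\mathfrak T$. For each $f\in\mathcal F$ take a
$(\delta,s,\delta^{-\eps})$-set of at least $M\ge1$ dyadic $\delta$-squares in
$[-1,1]^2$ meeting the graph of $f$. Then the total number of distinct squares is
at least $M\delta^{\,\eta-\min\{t,\,(s+t)/2,\,1\}}$.
\end{quote}

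We pass to arbitrary entropy profiles by cutting the range of scales into blocks,
a device that goes back to Keleti--Shmerkin \cite{ks}.

\begin{lem}\label{proj}
Let $0<s\le1$ and $h=b-a$, and suppose that
$H(V_{y+\eta}\mid P_{b,y})\ge s\eta$ for $0\le\eta\le h$. Let $\sigma(\xi)$ be the
slope of the greatest convex minorant of $\ent(\cdot,y)$ on $[a,b]$. Then
\begin{equation}\label{block}
F_y(a,b)\le\int_a^b\max\big\{0,\,\tfrac12(\sigma-s),\,\sigma-1\big\}\,d\xi .
\end{equation}
In particular,
\begin{align}
F_y^\circ(a,b)&\le\tfrac12\big(E(a,y)-E(b,y)\big),\label{half}\\
F_y^\circ(a,b)&\le\max_{a\le\xi\le b}E(\xi,y)-E(b,y)-\tfrac12sh.\label{gain}
\end{align}
\end{lem}

\begin{proof}
Assume $h>0$. Suppose first that $\ent(\xi,y)-\ent(a,y)\ge t(\xi-a)$ on $[a,b]$,
for some $t\in[0,2]$. We claim that
\begin{equation}\label{one}
F_y(a,b)\le\ent(b,y)-\ent(a,y)-h\min\{t,\tfrac12(s+t),1\}.
\end{equation}

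Let $Q=(P_{b,y},V_{y+h})$, with entropy $\ent_Q$. It is equivalent to
$(P_{a,y+h},U_b)$, so $F_y(a,b)=\ent_Q-\ent(a,y+h)$. Discard the atoms of $Q$
having less than a quarter of the average probability. Then discard the atoms of
$P_{b,y}$ in which less than a quarter of their original average probability
remains. At least half of the total mass survives. By uniformity and Markov's
inequality, there is an atom of $P_{a,y}$ which meets at least
$\rho^{\ent(a,y)-\ent(b,y)+o(1)}$ surviving atoms of $P_{b,y}$, and which,
together with its $O(1)$ neighbors, meets at most
$\rho^{\ent(a,y)-\ent(a,y+h)-o(1)}$ atoms of $P_{a,y+h}$.

Fix a flag $(u_0,v_0,p_0,q_0)$ in that atom. Pick one flag from each of the
surviving atoms which meet it, and attach to this flag the function
\[
f(\theta)=\rho^{-a-y}\big(p-p_0-\Xi(u,v_0+\rho^y\theta)
+\Xi(u_0,v_0+\rho^y\theta)\big).
\]
For two such functions, $|f'-\tilde f'|\asymp\rho^{-a}|u-\tilde u|$ and
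$|f''-\tilde f''|\ll\rho^{-a}|u-\tilde u|$. So after multiplying $\theta$ and $f$
by constants, we have a transversal family in the unit ball. Up to bounded
overlap, its $\rho^\eta$-balls are the atoms of $P_{a+\eta,y}$, and the squares of
side $\delta\asymp\rho^h$ in the $(\theta,f)$-plane are the atoms of $P_{a,y+h}$.

Comparing probabilities, a $\rho^\eta$-ball contains at most
$\rho^{\ent(a+\eta,y)-\ent(b,y)-o(1)}$ of our functions. Hence they form a
$(\delta,t,\delta^{-o(1)})$-set. Each carries at least
$M=\rho^{\ent(b,y)-\ent_Q+o(1)}$ surviving atoms of $Q$. By the hypothesis, at
most $\rho^{s\eta-o(1)}M$ of these share a value of $V_{y+\eta}$, so they give a
$(\delta,s,\delta^{-o(1)})$-set of squares on its graph. The quoted theorem yields
\[
\ent(a,y+h)-\ent(a,y)\ge\ent_Q-\ent(b,y)+h\min\{t,\tfrac12(s+t),1\},
\]
which is (\ref{one}).

In general, cut $[a,b]$ at minimizers of $\ent(\xi,y)-t\xi$, one for each
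$t\in\eps\Z$. The minorant touches $\ent(\cdot,y)$ at these points, and on each
piece $t\le\sigma\le t+\eps$ for some $t$. The hypothesis on $V$ passes to each
piece, because conditioning on less can only raise entropy. Apply (\ref{one}),
add the results by (\ref{subadd}), and let $\eps\to0$. This proves (\ref{block}).
The integrand is at most $\frac12\sigma$, giving (\ref{half}). It is also at most
$\frac12(1-s)+\max\{0,\sigma-1\}$, giving (\ref{gain}).
\end{proof}

\chapter{Wave Packets}

Let $g_1,g_2,g_3$ be supported in a fixed bounded interval, and let $a$ stay in a
bounded subset of $C_c^\infty(\R^2)$. Writing $(u_1,u_2,u_3)=(u,v,-u-v)$, we study
\begin{equation}\label{form}
\Lambda=\iint e^{i\lambda S(u,v)}a(u,v)\prod_jf_j(u_j)\,du\,dv,\qquad
f_j(u)=\lambda^{\frac12}\!\int g_j(p)\,e^{i\lambda pu}\,dp.
\end{equation}
Permuting the $u_j$ changes $\partial_u\partial_v(\partial_v-\partial_u)$ at most
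by a sign, so it preserves non-degeneracy. In this chapter we assume that $a$ is
supported in a square $J$ as in \S\ref{setup}, whichever two of the $u_j$ serve as
coordinates. We also assume that
\begin{equation}\label{norm}
\|g_j\|_2^2\,\|g_j\|_\infty\le1,\qquad|\Lambda|\ge\rho .
\end{equation}
In particular $\|f_j\|_2\ll1$. The idea of combining wave packets with Furstenberg
estimates is due to Wang--Wu \cite{ww}, in the context of Fourier restriction.

\section{Cells}

For $(u_c,v_c)\in(\rho\Z)^2$ within $O(\rho)$ of the support of $a$, write the
quadratic Taylor polynomial of $S$ at this point as $-\sum_jQ_j(u_j)$, with each
$Q_j$ quadratic. Then
\begin{equation}\label{taylor}
\Xi(u,v)=Q_1'(u)-Q_2'(v)+O\big(|u-u_c|^2+|v-v_c|^2\big).
\end{equation}
A \emph{cell} is a triple $c=(u_c,v_c,r)$ with $r\in\rho^2\Z$. Define
\[
A_j(c)=\sup_\beta\ \rho^{-\frac12}\Big|\int f_j(u_j)\,
\beta\Big(\frac{u_j-u_{j,c}}\rho\Big)\,e^{-i\lambda(Q_j(u_j)+ru_j)}\,du_j\Big|,
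\]
where $\beta$ runs over a suitably large bounded subset of $C_c^\infty(-3,3)$.
Then
\[
\Lambda\ll\rho^{\frac12}\sum_cA_1(c)A_2(c)A_3(c).
\]
To see this, cut $a$ smoothly into pieces at scale $\rho$. On each piece
$a\,e^{i\lambda(S+\sum Q_j)}$ is smooth at that scale, so a rapidly convergent
Fourier series separates its variables. If $G_j$ is supported in an interval
centered at $u_{j,c}$, and the three lengths total less than $4\pi\rho$, Poisson
summation gives
$\iint\prod G_j(u_j)=(2\pi\rho)^{-1}\sum_r\prod\widehat G_j(\lambda r)$.

Cells with large $|r|$, or with some $A_j(c)<\lambda^{-10}$, contribute
$o(\rho)$. So there are numbers $A_j\ge\lambda^{-10}$ and a set $\mathcal C$ of
cells, on which $r\ll1$ and $A_j(c)\asymp A_j$, such that
\begin{equation}\label{cells}
|\Lambda|\le\lambda^{o(1)}\rho^{\frac12}\,|\mathcal C|\,A_1A_2A_3 .
\end{equation}
Relabel so that $A_3\le\min\{A_1,A_2\}$. The function $f_3$ plays no further role.

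\section{Chains}

Let $n\to\infty$ sufficiently slowly, and put $\omega=\lambda^{1/n^3}$. For
$0\le k\le n$ set
\[
y_k=k/n,\qquad x_k=\tfrac12(3-y_k),\qquad z_k=x_k+y_k=3-x_k.
\]
Fix a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}\chi(u-l)^2=1$. A
\emph{packet} of level $k$ is a triple
$W=(u_W,v_W,r_W)\in\rho^{x_k}\Z\times\rho^{y_k}\Z\times\rho^{z_k}\Z$. We attach to
it
\begin{gather*}
p_W(u)=r_W+\Xi(u,v_W),\\
\phi_W(u)=(2\pi\rho^{x_k})^{-\frac12}\,\chi\big(\rho^{-x_k}(u-u_W)\big)
\exp\Big(i\lambda\int_0^up_W\Big).
\end{gather*}
For fixed $k$ and $v_W$, the $\phi_W$ form a Parseval frame of $L^2(\R)$.

The \emph{block} of a packet $W'$ of level $k+1$ is the triple
$G=(u_{W'},v_{W'},[r_{W'}]_{z_k})$, and $p_G$ is defined like $p_W$. A
\emph{parent} of $G$ is a packet $W$ of level $k$ with
\[
v_W=[v_G]_{y_k},\qquad|u_W-u_G|\le2\rho^{x_{k+1}},\qquad
|p_W(u_W)-p_G(u_W)|\le\omega\rho^{z_k}.
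\]
When $v_W=[v_G]_{y_k}$, the derivatives of $p_W-p_{W'}$ are $O(\rho^{y_k})$. Since
$\lambda\rho^{2x_k+y_k}=1$, integration by parts gives
\begin{equation}\label{expand}
\langle f_1,\phi_{W'}\rangle=\sum_{W\text{ parent of }G}
\langle f_1,\phi_W\rangle\langle\phi_W,\phi_{W'}\rangle+O(\lambda^{-100}).
\end{equation}

We now build a random chain $W_n,\dots,W_0$. Choose $c\in\mathcal C$ uniformly.
Expanding the test function for $A_1(c)$ in the frame with $v_W=v_c$, and using
(\ref{taylor}), we find a packet $W_n$ of level $n$ with
\[
u_{W_n}-u_c\ll\rho,\qquad|r_{W_n}-Q_2'(v_c)-r|\le\omega\rho^2,\qquad
|\langle f_1,\phi_{W_n}\rangle|\ge A_1/\omega^2 .
\]
Suppose $W_{k+1}$ has been chosen, with block $G_k$, and let $m_{k+1}$ be the dyadic
size of $|\langle f_1,\phi_{W_{k+1}}\rangle|^2$. Sort the parents of $G_k$ by the
dyadic size of $|\langle f_1,\phi_W\rangle|^2$. Select a size $m_k$ whose terms
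contribute at least $\omega^{-1}|\langle f_1,\phi_{W_{k+1}}\rangle|$ to
(\ref{expand}). Let $\mu_k$ be the number of parents of this size, and choose $W_k$
uniformly among them. Since $\mu_k\ll\omega\rho^{-1/(2n)}$, every coefficient in the
chain exceeds $\lambda^{-11}$, so the selection is always possible.

The triangle inequality gives
\begin{equation}\label{tri}
m_{k+1}\ll\omega^2\mu_k^2\,m_k\,\rho^{x_k-x_{k+1}}.
\end{equation}
Bessel's inequality, applied to the sum of $\langle f_1,\phi_W\rangle\phi_W$ over
the parents of size $m_k$, gives
\begin{equation}\label{bessel}
\#\{W'\text{ with block }G_k\text{ and size }m_{k+1}\text{ which select }m_k\}
\ll\omega^2\mu_k\,m_k/m_{k+1}.
\end{equation}

Starting from the same cell, and otherwise independently, build the mirror chain
for $f_2$. Let $u=u_{W_0}$, let $v$ be its counterpart in the mirror chain, and
put
\[
p=Q_1'(u)+r,\qquad q=p-\Xi(u,v)=Q_2'(v)+r+O(\omega\rho^2).
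\]
This is a random flag. Condition on an event of probability at least $1/\omega$,
so that the flag is uniform, and so that in both chains the $m_k$ and the dyadic
sizes of the $\mu_k$ are constant.

Let
\[
\D=\{(x,y)\,;\ x,y\ge0,\ 2x+y\le3,\ x+2y\le3\}.
\]
The first chain runs along the edge $2x+y=3$, the mirror chain runs along
$x+2y=3$, and the cells sit at the corner $(1,1)$.

\begin{lem}\label{axioms}
There are Lipschitz functions $B_1,B_2$ on $[0,\frac32]$ such that, with
\[
\Phi_j(y)=3B_j(y)-y,\qquad
\Theta_\theta(x,y)=E(x,y)+\theta\,\Phi_1(y)+(1-\theta)\,\Phi_2(x),
\]
the following statements hold, as do their mirror images (in which the indices
$1,2$ are also exchanged).
\begin{enumerate}
\item[\rm(a)] $B_1(y')-B_1(y)\le H(V_{y'}\mid P_{x,y})$ for $(x,y)\in\D$ and
$y\le y'\le\frac32$. In particular $B_1'\le1$.
\item[\rm(b)] $B_1$ is non-decreasing on $[1,\frac32]$.
\item[\rm(c)] $\Theta_{1/3}$ does not increase as one moves along the edge
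$2x+y=3$ toward $(1,1)$.
\item[\rm(d)] $E(x,0)+\Phi_1(0)\le0$ for $0\le x\le\frac32$.
\item[\rm(e)] $\log|\mathcal C|\to\ent(1,1)$, and
$2\log A_1\le B_1(1)-\ent(1,1)+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We work at finite $\lambda$ and take limits at the end. Summing the displacements
along the chain, with the help of (\ref{dd}), gives
\[
|u-u_{W_k}|\le\omega\rho^{x_k},\qquad|v-v_{W_k}|\le\omega\rho^{y_k},\qquad
|p-p_{W_k}(u)|\le\omega^2\rho^{z_k}.
\]
So $W_k$, $G_k$ and $c$ are equivalent to $P_{x_k,y_k}$, $P_{x_{k+1},y_{k+1},z_k}$
and $P_{1,1}$ respectively. Each equivalence leaves $\omega^{O(1)}$ possibilities,
and so costs $O(n^{-3})$ in entropy.

Put $\nu_k=\log\mu_k$ and $\nu_k'=H(W_{k+1}\mid G_k)$. Both are $O(1/n)$. Define
$\alpha_0=\log m_0$ and
\[
\alpha_{k+1}-\alpha_k=\min\{2\nu_k-(x_k-x_{k+1}),\ \nu_k-\nu_k'\}.
\]
By (\ref{tri}) and (\ref{bessel}), $\log m_n\le\alpha_n+o(1)$. Set
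\[
B_1(y_k)=\alpha_k+H(W_k),\qquad B_2(x_k)-B_2(x_{k+1})=\nu_k .
\]
The mirror chain similarly defines $B_2$ on $[0,1]$ and the increments of $B_1$ on
$[1,\frac32]$. After linear interpolation these functions are bounded and
uniformly Lipschitz, so we may pass to limits. Statements (b) and (e) are
immediate. So is (c), because
\begin{equation}\label{edge}
\Theta_{1/3}(x,y)=B_1(y)-\ent(x,y)+2B_2(x)-x+2\qquad\text{when }2x+y=3.
\end{equation}

Bessel's inequality gives $\alpha_0+H(W_0)\le\log\|g_1\|_2^2+o(1)$. On an atom of
$P_{x,0}$, the number $p$ is confined to an interval of length $O(\rho^x)$. Up to a
negligible error, $\langle f_1,\phi_{W_0}\rangle$ then depends only on the
restriction of $g_1$ to a fixed interval of length $\omega^3\rho^x$. Hence
\[
\alpha_0+H(W_0)-H(P_{x,0})\le\log\|g_1\|_\infty^2-x+o(1).
\]
Adding twice the previous inequality, and using (\ref{norm}), proves (d).

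For (a), let $\mathcal H_k$ consist of the cell, the whole mirror chain, and
$W_n,\dots,W_k$. Clearly $H(W_k\mid G_k)\le\nu_k+O(n^{-3})$. Before conditioning,
$W_k$ was uniform on $\mu_k$ values given $\mathcal H_{k+1}$. The conditioned law
has relative entropy at most $\log\omega$ with respect to the original one, so
$H(W_k\mid\mathcal H_{k+1})\ge\nu_k-O(n^{-3})$. Therefore
\begin{equation}\label{markov}
H(W_k\mid Z)=\nu_k+O(n^{-3})
\end{equation}
whenever $Z$ is a function of $\mathcal H_{k+1}$ and $G_k$ is a function of $Z$. It
follows that, given $W_k$, the mutual information between $(W_0,\dots,W_{k-1})$ and
$\mathcal H_k$ is $O(n^{-2})$. Also $(W_k,V_{y_{k+1}})$ is equivalent to
$(W_k,G_k)$. Thus, up to errors $O(n^{-2})$,
\begin{align*}
H(V_{y_{k+1}}\mid W_0,\dots,W_k)&=H(W_k,G_k)-H(W_k)\\
&=\nu_k-\nu_k'+H(W_{k+1})-H(W_k)\ \ge\ B_1(y_{k+1})-B_1(y_k).
\end{align*}
If $(x,y)\in\D$ and $y=y_l$ with $l\le k$, then $(W_0,\dots,W_k)$ determines both
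$P_{x,y}$ and $V_{y_k}$. So the same lower bound holds for
$H(V_{y_{k+1}}\mid P_{x,y},V_{y_k})$.

We treat the steps beyond 1 in mirror form. If $(x,y)\in\D$ and $x\le x_{k+1}$, then
$\mathcal H_{k+1}$ determines $U_{x_{k+1}}$, and also $P_{x,y}$, since $x+y\le2$.
Together with $U_{x_k}$ it determines $W_k$. By (\ref{markov}),
\[
H(U_{x_k}\mid P_{x,y},U_{x_{k+1}})\ge B_2(x_k)-B_2(x_{k+1})-O(n^{-3}).
\]
Summing $O(n)$ steps of the two kinds by the chain rule proves (a).
\end{proof}

\chapter{Trilinear Forms}

The next two lemmas use only Lemma \ref{proj} and properties (a)--(d). We write
$\bar x(y)=\min\{\frac12(3-y),\,3-2y\}$ for the largest $x$ with $(x,y)\in\D$.

\section{Propagation}

We first carry the non-concentration condition (d) into the interior of $\D$.

\begin{lem}\label{prop}
If $(x,y_1)\in\D$ and $0\le y_0\le y_1$, then
\[
E(x,y_1)+\tfrac12\Phi_1(y_1)+\tfrac12\min_{[y_0,y_1]}\Phi_1
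\le\max_{x\le\xi\le\bar x(y_0)}E(\xi,y_0)+\Phi_1(y_0).
\]
\end{lem}

\begin{proof}
For $y_0\le y\le y_1$ define the Lipschitz functions
\[
N(\xi,y)=E(\xi,y)+B_1(y)-\tfrac12y,\qquad
\kappa(y)=\max_{x\le\xi\le\bar x(y)}N(\xi,y).
\]
Let $y<y'\le y_1$ and $x\le a\le\bar x(y')$. We compare $N(a,y')$ with values at
height $y$.

Suppose first that $b:=a+y'-y\le\bar x(y)$, as is always the case when $y\ge1$. The
pairs $(P_{a,y'},U_b)$ and $(P_{b,y},V_{y'})$ are equivalent, so (a) gives
\begin{equation}\label{direct}
N(a,y')\le N(b,y)+F_y^\circ(a,b).
\end{equation}

Otherwise put $c=\bar x(y)$, $b=3-a-y'$ and $y''=3-2b$. Then $a\le b<c$ and
$y<y''\le1$. Both $(b,y'')$ and $(c,y)$ lie on the edge $2x+y=3$, and
$b+y''=a+y'$. By (c), (\ref{edge}), and the mirror image of (a) at the point
$(b,\,y+c-b)\in\D$,
\[
N(b,y'')-N(c,y)\le2\big(B_2(c)-B_2(b)\big)-(c-b)\le2F_y^\circ(b,c).
\]
Combining this with (\ref{direct}) from height $y''$, and using $F_{y''}\le F_y$,
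\begin{equation}\label{reflect}
N(a,y')\le N(c,y)+F_y^\circ(a,b)+2F_y^\circ(b,c).
\end{equation}

Call $y\in(y_0,y_1)$ \emph{good} if $B_1'(y)$ exists and is positive. Let $y$ be
good. By (a), the hypothesis of Lemma \ref{proj} holds on short intervals for any
positive $s<B_1'(y)$. Since $H(V_{y+\eta}\mid P_{b,y})$ is non-decreasing in $\eta$,
it also holds on all the intervals above for some $s>0$. Inserting (\ref{half})
into either (\ref{direct}) or (\ref{reflect}) gives
$N(a,y')\le\frac12(N(a,y)+N(b,y))$. Hence
\begin{equation}\label{record}
\kappa(y')\le\kappa(y)\qquad\text{for good }y\text{ and all }y'\in[y,y_1].
\end{equation}

Next we show that $\kappa'\le-\frac12B_1'$ at almost every good $y$. Let
$0<s<B_1'(y)$, and let $y'$ be close to $y$. If $y\ge1$ or
$N(\bar x(y),y)<\kappa(y)$, a maximizer $a$ for $\kappa(y')$ falls under
(\ref{direct}). Then (\ref{gain}) gives $\kappa(y')\le\kappa(y)-\frac12s(y'-y)$. In
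the remaining case, take $a=b=\bar x(y')$ in (\ref{reflect}). Now
$c-b=\frac12(y'-y)$, and (\ref{gain}) gives
\[
N(\bar x(y'),y')\le N(\bar x(y),y)-\tfrac12s(y'-y).
\]
The non-negative function $\kappa-N(\bar x(\cdot),\cdot)$ vanishes at $y$, so its
derivative there is zero if it exists. This proves the assertion.

The function $\bar\kappa(y)=\max_{[y,y_1]}\kappa$ is Lipschitz and non-increasing.
By (\ref{record}) it equals $\kappa$ at good points, and so $\bar\kappa'=\kappa'$ at
almost all of them. Therefore $\bar\kappa+\frac12B_1$ is non-increasing. Let $y_*$
be the infimum of the good points, or $y_1$ if there are none. Then
$\bar\kappa(y_*)=\kappa(y_*)$. Since $N+\frac12B_1=E+\frac12\Phi_1$, we obtain
\[
E(x,y_1)+\tfrac12\Phi_1(y_1)+\tfrac12\Phi_1(y_*)
\le\kappa(y_*)-\tfrac12y_*+2B_1(y_*).
\]
Finally, $B_1(y_*)\le B_1(y_0)$, and $\kappa(y)-\frac12y$ is non-increasing by (a).
So we may replace $y_*$ by $y_0$ on the right, which gives the lemma.
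\end{proof}

Taking $y_0=0$ and using (d), we find that throughout $\D$,
\begin{equation}\label{minima}
E(x,y)+\min_{[0,y]}\Phi_1\le0,\qquad E(x,y)+\min_{[0,x]}\Phi_2\le0 .
\end{equation}

\section{The Corner}

\begin{lem}\label{corner}
$\Theta_\theta(1,1)\le0$ for some $\theta\in\{\frac13,\frac12,\frac23\}$.
\end{lem}

\begin{proof}
Let $y_0$ and $x_0$ minimize $\Phi_1$ and $\Phi_2$ respectively on $[0,1]$. For
$(x,y)\in\D$ with $y_0\le y\le1$, and $\theta\le\frac12$, Lemma \ref{prop} gives
\begin{equation}\label{down}
E(x,y)+\theta\,\Phi_1(y)\le E(\xi,y_0)+\theta\,\Phi_1(y_0)
\qquad\text{for some }\xi\in[x,\bar x(y_0)].
\end{equation}

Suppose that the minimum of $\Phi_2$ on $[0,\bar x(y_0)]$ is attained at some
$x\ge1$. By (c) and (\ref{down}), and then (\ref{minima}) at $(\xi,y_0)$,
\[
\Theta_{1/3}(1,1)\le\Theta_{1/3}(x,3-2x)
\le E(\xi,y_0)+\tfrac13\Phi_1(y_0)+\tfrac23\Phi_2(x)\le0 .
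\]
The mirror situation gives $\Theta_{2/3}(1,1)\le0$. So we may assume that
\begin{equation}\label{frost}
\Phi_2\ge\Phi_2(x_0)\text{ on }[0,\bar x(y_0)],\qquad
\Phi_1\ge\Phi_1(y_0)\text{ on }[0,\bar x(x_0)].
\end{equation}
By symmetry we may also assume $y_0\le x_0$. Note that
$\Theta_\theta(x_0,y_0)\le0$ for $0\le\theta\le1$, by (\ref{minima}).

Let $x_0\le a\le b\le\bar x(y_0)$. Since $a\ge y_0$, the point $(a,\,y_0+b-a)$ lies in
$\D$. By the mirror image of (a), $B_2(b)-B_2(a)\le F_{y_0}(a,b)$. Also
$y_0+b-a\le\bar x(x_0)$, so by (a) and (\ref{frost}), Lemma \ref{proj} applies with
$s=\frac13$:
\begin{equation}\label{third}
B_2(b)-B_2(a)\le\int_a^b\max\big\{0,\,\tfrac12(\sigma-\tfrac13),\,
\sigma-1\big\}\,d\xi .
\end{equation}

Let $z$ minimize $\ent(\xi,y_0)-\frac53\xi$ on $[x_0,\bar x(y_0)]$. On $[x_0,z]$ we
have $\sigma\le\frac53$. We also have $\sigma\ge\frac13$ there. Otherwise
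(\ref{third}), on the initial interval $[x_0,b]$ where $\sigma\le\frac13$, would give
$B_2(b)\le B_2(x_0)$, contrary to (\ref{frost}). Thus (\ref{third}) on $[x_0,z]$ says
that $\Theta_{1/3}(z,y_0)\le\Theta_{1/3}(x_0,y_0)$. As $\Phi_2(z)\ge\Phi_2(x_0)$, the
same holds for $\Theta_{1/2}$. Hence
\begin{equation}\label{atz}
\Theta_{1/3}(z,y_0)\le0,\qquad\Theta_{1/2}(z,y_0)\le0 .
\end{equation}
For $z\le\xi\le\bar x(y_0)$, the minorant on $[z,\xi]$ has $\sigma\ge\frac53$. So
$E(\xi,y_0)\le E(z,y_0)$, and (\ref{third}) gives
\begin{equation}\label{flat}
B_2(\xi)-B_2(z)\le E(z,y_0)-E(\xi,y_0).
\end{equation}

If $z\ge1$, then (c), (\ref{down}) and (\ref{atz}) give
\[
\Theta_{1/3}(1,1)\le\Theta_{1/3}(z,3-2z)\le\Theta_{1/3}(z,y_0)\le0 .
\]
If $z<1$, take $\xi\ge1$ from (\ref{down}) at the point $(1,1)$, with
$\theta=\frac12$. By $B_2'\le1$ and (b),
\[
\tfrac12\big(\Phi_2(1)-\Phi_2(z)\big)\le B_2(1)-B_2(z)\le B_2(\xi)-B_2(z).
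\]
Together with (\ref{down}) and (\ref{flat}), this gives
$\Theta_{1/2}(1,1)\le\Theta_{1/2}(z,y_0)\le0$.
\end{proof}

\section{The Multiplier Estimate}

For the form (\ref{form}), Li \cite{li} proved decay $\lambda^{-1/6}$ in terms of
the $L^2$ norms of the $f_j$. Gressman--Xiao \cite{gx} proved $\lambda^{-1/4}$ in
terms of their $L^\infty$ norms, and pointed out the gap between this and
$\lambda^{-1/3}$. We need a bound in terms of the $g_j$.

\begin{thm}\label{mult}
Let $S$ and $a$ range over bounded subsets of $C_c^\infty(\R^2)$, with $S$ real and
non-degenerate on the support of $a$. Let the $g_j$ be supported in a fixed bounded
interval. Then for $\lambda\ge1$,
\[
\Lambda\ll_\eps\lambda^{-\frac13+\eps}\,\|g_1\|_3\,\|g_2\|_3\,\|g_3\|_3 .
\]
\end{thm}

\begin{proof}
By a partition of unity, we may assume that $a$ has small support. Normalize
$\|g_j\|_3=1$. The part of $g_j$ where $|g_j|>\lambda^{10}$ has $L^1$ norm at most
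$\lambda^{-20}$, and may be dropped. Split the rest into the part where
$|g_j|\le1$ and $O(\ln\lambda)$ dyadic parts. Each part $g$ satisfies
$\|g\|_2^2\|g\|_\infty\ll1$.

So if the theorem fails, there is a sequence satisfying (\ref{norm}) with
$\log|\Lambda|\ge-1+\eps$, for some $\eps>0$. Take $\theta$ from Lemma
\ref{corner}. Since $A_3$ is the smallest of the $A_j$ and
$\frac13\le\theta\le\frac23$, we have $A_1A_2A_3\le A_1^{3\theta}A_2^{3-3\theta}$.
By (\ref{cells}) and (e),
\begin{align*}
\log|\Lambda|&\le-\tfrac12-\tfrac12\ent(1,1)
+\tfrac32\big(\theta B_1(1)+(1-\theta)B_2(1)\big)+o(1)\\
&=-1+\tfrac12\Theta_\theta(1,1)+o(1)\ \le\ -1+o(1),
\end{align*}
a contradiction.
\end{proof}

The exponent is best possible in general. Consider a cell at which $a$ and the three
$Q_j''$ are non-zero, and take
$f_j=\beta((u_j-u_{j,c})/\rho)\,e^{i\lambda Q_j}$ with $\beta$ a narrow bump. Then
$|\Lambda|\asymp\rho^2$ and $\|g_j\|_3^3\asymp\rho$, the tails of $g_j$ being
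negligible.

\chapter{Conclusion}

\section{Triple Product Inequalities}

From now on $z=x+iy$ denotes a point of the upper half-plane $\h$, and
$G={\rm PGL}_2(\R)$ is its isometry group. Let $\Gamma\subset{\rm PSL}_2(\R)$ be
discrete, and let $\psi_1,\psi_2,\psi_3$ be Laplace eigenfunctions on
$X=\Gamma\lmod\h$ with eigenvalues $\frac14+t_j^2$. Put $T=\max_jt_j$ and
$\tau_j=t_j/T$. We assume that $T\ge1$ and, for a fixed $c>0$,
\begin{equation}\label{generic}
t_j\ge cT,\qquad|t_1\pm t_2\pm t_3|\ge cT\quad\text{for all signs.}
\end{equation}

The following calculation will be used twice. For $\xi_1+\xi_2+\xi_3=0$, define
\[
R_j=\frac{\tau_j}{\xi_j},\qquad
\gamma=\frac{\tau_1^2+\tau_2^2-\tau_3^2}{2\tau_1\tau_2},\qquad
D=\big(R_1^2+R_2^2+2\gamma R_1R_2\big)^{\frac12}.
\]
Then
\begin{equation}\label{curv}
\frac{\partial^2D}{\partial R_1\,\partial R_2}=\frac{(\gamma^2-1)R_1R_2}{D^3},
\qquad4\tau_1^2\tau_2^2(\gamma^2-1)=\prod_{\pm,\pm}(\tau_1\pm\tau_2\pm\tau_3).
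\end{equation}
Suppose that a phase $S(\xi_1,\xi_2)$ has $\Xi=\pm D$, up to adding a function of
$\xi_1$ and a function of $\xi_2$. By (\ref{generic}) and (\ref{curv}), it is
non-degenerate wherever $|\xi_1|,|\xi_2|,D\asymp1$.

Call a smooth function $w$ on $X$ a \emph{weight} if it and each of its covariant
derivatives are bounded. Examples are $w=1$ and $w\in C_c^\infty(X)$.

\begin{thm}\label{surf}
Assume (\ref{generic}), and suppose that $t_1,t_2,t_3$ are the sides of a triangle.
Then for every weight $w$,
\[
\int_Xw\,\psi_1\psi_2\psi_3\,\dv\ll_{c,w,\eps}T^{-\frac13+\eps}
\prod_j\|\psi_j\|_{L^3(X)}.
\]
\end{thm}

\begin{proof}
We may assume that $T$ is large. It suffices to prove, for eigenfunctions on $\h$
and $W$ in a bounded subset of $C_c^\infty(B(i,1))$, that
\begin{equation}\label{local}
\int_\h W\psi_1\psi_2\psi_3\,dx\,dy\ll T^{-\frac13+\eps}
\prod_j\|\psi_j\|_{L^3(B(i,2))}.
\end{equation}
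Indeed, apply this to the $\psi_j(gz)$, with $W$ equal to $w(gz)$ times a fixed bump.
Then integrate over $g\in\Gamma\lmod G$ and use H\"older's inequality.

Like Wang--Zhang \cite{wz}, we begin with a reproducing kernel of Sogge's type
\cite{sogge}. Fix a non-zero $b\ge0$ in $C_c^\infty(\frac1{20},\frac1{10})$. The mean
value property, and the asymptotic formula
\[
P_{-\frac12+it}(\cosh r)=\big(\tfrac\pi2t\sinh r\big)^{-\frac12}
\cos(tr-\tfrac\pi4)+O(t^{-\frac32})
\]
for the spherical function, give
\[
\psi_j(z)=c_j\int_\h e^{it_jd(z,z_j)}\,b(d(z,z_j))\,\psi_j(z_j)\,
\tfrac{dx_j\,dy_j}{y_j^2},\qquad|c_j|\asymp T^{\frac12}.
\]

Insert this in (\ref{local}), and restrict each of $z,z_1,z_2,z_3$ to a small ball by
a partition of unity. Three directions can always be rotated so that each makes an
angle at least $\pi/12$ with both coordinate axes. Along a geodesic of length
$\frac1{10}$, the Euclidean direction turns by at most $\frac1{10}$. So after an
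isometry, the segments from $z_j$ to $z$ stay uniformly away from both the horizontal
and the vertical direction.

Fix the $y_j$, and let $g_j(x_j)$ be $\psi_j(z_j)$ times its cutoff. Write $W$ as a
Fourier integral in $x$. Factor $e^{ikx}=e^{ik(x-x_3)}e^{ikx_3}$, and absorb the
second factor in $g_3$. The transform of $W$ decays rapidly in $k$, so we may treat
each $k$ separately. The kernel now depends only on $y$ and the $p_j=x-x_j$. By
Plancherel's theorem, we have to bound
\begin{gather*}
T^{\frac72}\iint m(\xi)\prod_j\widehat g_j(T\xi_j)\,d\xi_1\,d\xi_2,
\qquad\text{where}\\
m(\xi)=\int A(p,y)\exp\Big(iT\sum_j\big(\tau_j\,d(p_j+iy,iy_j)-\xi_jp_j\big)\Big)
\,dp\,dy,
\end{gather*}
and $A$ is a smooth amplitude of small support.

At a critical point in $p_j$, the number $\xi_j$ is the conserved horizontal momentum
of the $j$th geodesic. At height $s$, its momentum in an orthonormal frame is
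$(\xi_js,\eta_j(s))$, where $\eta_j(s)=\pm(\tau_j^2-\xi_j^2s^2)^{1/2}$. By our choice
of coordinates, $|\xi_j|,|\eta_j|\asymp1$. Moreover,
\[
p_j=\int_{y_j}^y\frac{\xi_js}{\eta_j(s)}\,ds=\frac{\eta_j(y_j)-\eta_j(y)}{\xi_j},
\qquad\frac{\partial p_j}{\partial\xi_j}
=\int_{y_j}^y\frac{\tau_j^2s}{\eta_j(s)^3}\,ds\ne0 .
\]
So the critical point is non-singular, and the critical value is
$\int_{y_j}^y\eta_j(s)\,ds/s$.

The remaining phase is stationary in $y$ when $\sum\eta_j=0$, where
$\eta_j=\eta_j(y)$. The vectors $(\xi_jy,\eta_j)$ then form a triangle with sides
$\tau_j$. The second derivative is
\[
-\sum_j\frac{\xi_j^2}{\eta_j}
=\frac{(\xi_1\eta_2-\xi_2\eta_1)^2}{\eta_1\eta_2\eta_3},
\]
which is bounded away from zero by (\ref{generic}). After refining the partition if
necessary, stationary phase gives $m=T^{-2}a\,e^{iTS}$, up to an error decaying
rapidly in $T$ and $\xi$.

Here $\Xi=p_1-p_2$. Up to functions of one variable, this is
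$\eta_2/\xi_2-\eta_1/\xi_1$, which is bounded away from zero. The law of cosines,
$2(\xi_1\xi_2y^2+\eta_1\eta_2)=\tau_3^2-\tau_1^2-\tau_2^2$, shows that
$(\eta_2/\xi_2-\eta_1/\xi_1)^2=D^2$. Thus $S$ is non-degenerate. After reflecting the
$g_j$, our integral is the form (\ref{form}) with $\lambda=T$. Apply Theorem
\ref{mult}, and integrate over the $y_j$ to obtain (\ref{local}).
\end{proof}

\section{Applications to Quantum Chaos}

Now let $X=\SL_2\Z\lmod\h$, and let $\psi$ be a real $L^2$-normalized Hecke--Maass
cusp form with eigenvalue $\frac14+t^2$. In the random wave model of Berry and
Hejhal, the values of $\psi$ become Gaussian, so its third moment should vanish in
the limit.

Watson \cite[Theorem 5]{wat} proved this with the rate $t^{-1/6+\eps}$. His identity
shows that the square of the moment is
\[
t^{-2+o(1)}\,L(\tfrac12,{\rm Sym}^3\psi)\,L(\tfrac12,\psi)^2 .
\]
He applied convexity to the first $L$-value and the Weyl bound of Ivi\'c \cite{ivic}
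to the second. Nelson's subconvexity theorem \cite{nel} applies to the symmetric
cube, and improves the exponent by a very small amount.

For compactly supported weights, Huang \cite{huang} obtained $t^{-1/12+\eps}$. Guo
\cite{guo} obtained $t^{-1/6+\eps}$, as well as $t^{-1/3+\eps}$ for Eisenstein series.
Wang--Zhang \cite{wz} proved $t^{-1/6}$ wherever the curvature of a surface does not
vanish, and showed that this is sharp for local solutions. For cusp forms we double
the exponent.

\begin{thm}\label{moment}
For every weight $w$ on $X=\SL_2\Z\lmod\h$, in particular for $w=1$,
\[
\int_Xw\,\psi^3\,\dv\ll_{w,\eps}t^{-\frac13+\eps}.
\]
\end{thm}

Thus $L(\frac12,{\rm Sym}^3\psi)\,L(\frac12,\psi)^2\ll t^{4/3+\eps}$. This is what
the Weyl bound for the symmetric cube would give, although we do not prove that bound
itself.

When two of three forms are fixed, Bernstein--Reznikov \cite{br2} bounded the triple
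product $L$-function by $T^{5/3+\eps}$, and Blomer--Jana--Nelson \cite{bjn} reached
$T^{4/3+\eps}$. We obtain the latter exponent with all three forms varying. No
triangle inequality is required.

\begin{thm}\label{weyl}
Let $\psi_1,\psi_2,\psi_3$ be Hecke--Maass cusp forms for $\SL_2\Z$ satisfying
(\ref{generic}), whose product is even under $z\mapsto-\bar z$. Then
\[
L(\tfrac12,\psi_1\times\psi_2\times\psi_3)\ll_{c,\eps}T^{\frac43+\eps}.
\]
\end{thm}

The analytic conductor here is $\asymp T^8$, so this is its sixth root. We prove
nothing when the conductor drops, which is the case relevant to quantum unique
ergodicity. The Lindel\"of bound $T^\eps$, and with it the rate $t^{-1+\eps}$ for the
unweighted third moment, also remains open. Since Theorem \ref{mult} is sharp, going
further by this route would require more information than $L^3$ norms.

\subsection{Proofs}

Ki \cite[Theorem 1]{ki} proved that $\|\psi\|_{L^4(X)}\ll_\eps t^\eps$ for every
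$L^2$-normalized Hecke--Maass cusp form for $\SL_2\Z$. Hence
\begin{equation}\label{l3}
\|\psi\|_3^3\le\|\psi\|_2\,\|\psi\|_4^2\ll_\eps t^\eps .
\end{equation}

\begin{proof}[Proof of Theorem \ref{moment}]
Apply Theorem \ref{surf} with $\psi_1=\psi_2=\psi_3=\psi$, and use (\ref{l3}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Normalize $\|\psi_j\|_2=1$. Writing $L^*$ for completed $L$-functions, Watson's
identity \cite[Theorem 3]{wat} reads
\[
\Big|\int_X\psi_1\psi_2\psi_3\,\dv\Big|^2
=\frac{L^*(\frac12,\psi_1\times\psi_2\times\psi_3)}{8\prod_jL^*(1,\Ad\,\psi_j)}.
\]
When the $t_j$ do not form a triangle, the gamma factors make this exponentially
small. We therefore change the test vectors, following Bernstein--Reznikov
\cite{br1}.

The function $g\mapsto\psi_j(gi)$ on $\Gamma\lmod G$ generates a spherical principal
series. In its line model, $g\mapsto\psi_j(g(p+iy))$ corresponds, up to an absolute
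constant, to $e_j(\sigma-p)$, where
\[
e_j(\sigma)=\big(y/(y^2+\sigma^2)\big)^{\frac12-it_j}.
\]
Invariant trilinear forms for $G$ are unique up to scaling (see \cite{br1}). So the
integral over $\Gamma\lmod G$ of a product of three vectors equals $C\ell$ for some
constant $C$, where
\[
\ell(\phi_1,\phi_2,\phi_3)=\int_{\R^3}\prod_j\phi_j(\sigma_j)\,
|\sigma_k-\sigma_l|^{-\frac12+i\beta_j}\,d\sigma,\qquad\beta_j=t_j-t_k-t_l,
\]
and $\{j,k,l\}=\{1,2,3\}$. By the evaluation in the appendix of \cite{br1},
$|\ell(e_1,e_2,e_3)|^2$ is an absolute constant times
\[
\prod_{\{\pm\}^3}\Gamma\big(\tfrac14+\tfrac i2(\pm t_1\pm t_2\pm t_3)\big)
\Big/\prod_j|\Gamma(\tfrac12+it_j)|^2 .
\]
These are the gamma factors in Watson's identity. As
$L(1,\Ad\,\psi_j)\ll T^\eps$ by \cite{iw}, we get
$L(\frac12,\psi_1\times\psi_2\times\psi_3)\ll T^\eps|C|^2$. In view of (\ref{l3}), it
remains to show that
\begin{equation}\label{const}
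C\ll T^{\frac23+\eps}\prod_j\|\psi_j\|_3 .
\end{equation}

The Fourier transform of $|\sigma|^{-1/2+i\beta}$ is $|\zeta|^{-1/2-i\beta}$ times a
number of modulus $\sqrt{2\pi}$. So, up to a factor of constant modulus,
\begin{gather*}
\ell(\phi_1,\phi_2,\phi_3)=T^{\frac32}\iint M(\xi)\prod_j\widehat\phi_j(T\xi_j)
\,d\xi_1\,d\xi_2,\\
M(\xi)=\int_\R|\zeta|^{-\frac12-i\beta_3}\,|\zeta-\xi_1|^{-\frac12-i\beta_2}\,
|\zeta+\xi_2|^{-\frac12-i\beta_1}\,d\zeta .
\end{gather*}
We keep $(\xi_1,\xi_2)$ in a small fixed disc about $(1,\pm2)$, with the sign chosen
so that $\gamma R_1R_2\ge0$. Then $D\asymp1$.

By (\ref{generic}), the $\beta_j$ and their sum have size $\asymp T$. Integration by
parts in a logarithmic coordinate therefore removes neighborhoods of
$\zeta=0,\xi_1,-\xi_2,\infty$. The critical points satisfy
\[
\frac{\beta_3}\zeta+\frac{\beta_2}{\zeta-\xi_1}+\frac{\beta_1}{\zeta+\xi_2}=0 .
\]
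If $TS$ denotes the critical value of the phase, then $\Xi=\beta_3/(T\zeta)$, and this
equation becomes
\[
\Xi^2+2(R_1-R_2)\,\Xi-2(1+\gamma)R_1R_2=0,\qquad\text{that is,}\quad
\Xi=R_2-R_1\pm D.
\]
The roots are simple and non-zero. Hence $T^{1/2}M=\sum_\pm a_\pm e^{iTS_\pm}$ up to a
negligible error, with $|a_\pm|\asymp1$. Both $S_\pm$ are non-degenerate by
(\ref{curv}), and $\nabla(S_+-S_-)\ne0$.

Take $y=c/10$. The integral defining $\widehat e_j(T\xi_j)$ has the two simple
critical points $\sigma=R_j\pm(R_j^2-y^2)^{1/2}$. So $T^{1/2}\widehat e_j(T\xi_j)$ is
also a sum of two waves with amplitudes $\asymp1$. Their phases depend on $\xi_j$
alone, and have distinct derivatives.

Thus $T^2M\prod_j\widehat e_j(T\xi_j)$ equals, up to a negligible error, a sum
$\Pi(\xi)$ of sixteen terms $a\,e^{iTS}$ with $S$ non-degenerate. Each of its four
factors has modulus at least $\delta$ outside a set of measure $O(\delta)$. Let
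$m=b\,\overline\Pi$, where $b\ge0$ is a fixed bump on our disc. Then
$\iint m\,\Pi\gg1$. Define
\begin{gather*}
K(p,q)=T^2\iint m(\xi)\,e^{iT(p\xi_1+q\xi_2)}\,d\xi_1\,d\xi_2,\\
I=\iint K(p,q)\int_{\Gamma\lmod G}\psi_1(g(p+iy))\,\psi_2(g(q+iy))\,\psi_3(g(iy))
\,dg\,dp\,dq .
\end{gather*}
The formula for $\ell$ shows that $|I|\asymp T^{-1/2}|C|$.

To bound $I$ from above we use Calder\'on's transference argument. By invariance of
$dg$, we may add $x$ to all three points and average over $0\le x\le1$. The kernel $K$
decays rapidly in $T$ and $(p,q)$ outside a fixed bounded set. So up to a negligible
error, $I$ is the integral over $g\in\Gamma\lmod G$ of
\[
\iiint K(p,q)\,g_1(x+p)\,g_2(x+q)\,g_3(x)\,dx\,dp\,dq,
\]
where $g_j(x)$ is $\psi_j(g(x+iy))$ restricted to a fixed bounded interval. This
expression is $T^{1/2}$ times a sum of sixteen forms (\ref{form}) with $\lambda=T$.
Theorem \ref{mult} and H\"older's inequality on $\Gamma\lmod G$ give
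$I\ll T^{1/6+\eps}\prod_j\|\psi_j\|_3$, which proves (\ref{const}).
\end{proof}

\end{document}
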